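\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tw}{\operatorname{tw}}

\title{The signature and the Pontryagin numbers of triangulated manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed oriented manifold of dimension $4k$, triangulated with $N$ simplices and with no bound on the degrees of the vertices. The signature of $M$ is $O(N)$. We determine the growth of all the other Pontryagin numbers: each of them is at most $e^{CN}$, and each linear combination which is not a multiple of the signature attains $e^{cN}$ on smooth simply connected manifolds. More precisely, let $\Delta(x)$ be the least number of simplices needed to represent an oriented cobordism class $x$, and let $\|x\|$ be the largest absolute value of its Pontryagin numbers. We prove that
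$$\Delta(x)\asymp|\sigma(x)|+\log(2+\|x\|).$$
It follows that the signature is the only Pontryagin number which passes to measured limits of triangulations, and the only one which is bounded on aspherical manifolds by a multiple of the integral foliated simplicial volume. An appendix contains the spectral density estimate used in the proofs.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed oriented PL manifold of dimension $n=4k$, triangulated with $N$ simplices of top dimension. Three classical arguments estimate characteristic numbers of $M$ in terms of $N$.
\begin{itemize}
\item The \underline{homological estimate}. The signature satisfies $|\sigma(M)|\le b_{2k}(M)\le C_nN$.
\item The \underline{local estimate}. Every Pontryagin number is a sum, over the vertices, of a function of the oriented link \cite{LR,Ga}. It is therefore $O(N)$ if the degrees of the vertices are bounded in advance.
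\item The \underline{measured estimate}. The signature equals the $L^2$--signature, a difference of von Neumann dimensions \cite{At,LS1}. Hence it is bounded by a multiple of the integral foliated simplicial volume, which is at most $N$ \cite{Sch,FLPS}.
\end{itemize}

These estimates belong to the quantitative cobordism theory proposed by Gromov \cite{Gr1,Gr2}. The almost linear null--cobordisms of Chambers, Dotterrer, Manin and Weinberger \cite{CDMW} and of Manin and Weinberger \cite{MW} concern bounded geometry, where the local estimate is available. When one just counts simplices, as in the recent work of Lim \cite{Lim}, one relies on the ordinary and the $L^2$ signature. The homological argument does not reach further: by Kotschick \cite{Ko}, only the multiples of the signature are bounded by Betti numbers.

\medskip
\noindent How large can the other Pontryagin numbers be if the degrees are not bounded?
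\medskip

The question arises from dimension $8$ on. To our knowledge it has been open even for $p_1^2$ in dimension $8$: we know of no earlier example with superlinear growth, and of no earlier exponential upper bound. We answer it in all dimensions. By a \emph{Pontryagin number} $\varphi$ we mean from now on any real linear combination of the usual ones.

\begin{theorem}\label{growth}
Let $\varphi$ be a Pontryagin number in dimension $n=4k$. There are constants $c,C>0$ with the following properties.
\begin{enumerate}
\item Every closed oriented PL $n$--manifold with $N$ simplices has $|\varphi(M)|\le e^{CN}$.
\item If $\varphi$ is not a multiple of the signature, then for every large $N$ there is a smooth simply connected closed $n$--manifold with at most $N$ simplices and $|\varphi(M)|\ge e^{cN}$.
\end{enumerate}
\end{theorem}

For $x\in\Omega_n^{SO}$ let $\Delta(x)$ be the least number of simplices of a nonempty smooth manifold in the class $x$. Put $\|x\|=\max_I|p_I(x)|$.

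\begin{theorem}\label{complexity}
For $n=4k$ there is $C>0$ such that, for all $x\in\Omega^{SO}_n$,
$$C^{-1}\big(|\sigma(x)|+\log(2+\|x\|)\big)\le\Delta(x)\le C\big(|\sigma(x)|+\log(2+\|x\|)\big).$$
\end{theorem}

The next statement shows that the measured theory of the signature has no counterpart for any other Pontryagin number.

\begin{theorem}\label{only}
For a Pontryagin number $\varphi$ the following are equivalent.
\begin{enumerate}
\item $\varphi$ is a multiple of the signature.
\item $|\varphi(M)|$ is bounded by a multiple of the number $N(M)$ of simplices.
\item $\varphi(M_j)/N(M_j)$ has a finite limit for every sequence $(M_j)$ of triangulated manifolds converging in the sense of Benjamini and Schramm.
\item On closed aspherical PL manifolds, $|\varphi|$ is bounded by a multiple of the integral foliated simplicial volume.
\end{enumerate}
\end{theorem}

\begin{cor}\label{asph}
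If $\varphi$ is not a multiple of the signature, there are $c>0$ and closed aspherical PL manifolds $A_j$, with word hyperbolic fundamental groups, such that $|\varphi(A_j)|\to\infty$ and $|\varphi(A_j)|\ge e^{c\|A_j\|}$. Here $\|A_j\|$ is the simplicial volume.
\end{cor}

Proposition~\ref{limit} uses a spectral cut, as in the proof of the signature formula for measured foliations with boundary by Antonini \cite{An}, which follows L\"uck and Schick \cite{LS1}. There the boundary operator has no spectral gap. One removes the spectral window $(0,\gamma]$, whose von Neumann dimension is small, and the signature changes by at most that dimension. We apply the same cut to the matrices of a triangulation, with L\"uck's integrality argument \cite{Lu} to control the window. For the signature this gives the limit in Theorem~\ref{only}. The other Pontryagin numbers involve products of $L$--classes, and to multiply them one has to invert Poincar\'e duality on cochains. The eigenvalues in the window then matter, and the same estimate shows that they are at worst exponentially small. This gives the upper bound.

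For the lower bound we build manifolds with boundary which have bounded geometry and a long end, and we cone off the boundary. The boundary correction is harmless for the signature, but it is exponentially large for a product of two $L$--classes. As PL manifolds, the examples are plumbings of the kind introduced by Milnor \cite{Mi}. What is new is their triangulation, which uses a telescope of maps of degree two. Such telescopes are a known source of exponential phenomena; see for instance Freedman and Krushkal \cite{FK}.

\section{Geometric setting}

A \emph{triangulated manifold} is a finite combinatorial manifold, and $N(M)$ is the number of its top--dimensional simplices. A triangulation of a smooth manifold means a triangulation of its underlying PL manifold. The total number of simplices is at most $2^{n+1}N(M)$. The \emph{degree} of a simplex is the number of top simplices containing it. Cochain spaces carry the scalar product for which the simplices are orthonormal. The letter $C$ denotes constants which depend only on $n$ and on $\varphi$, and may change from line to line.

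Connected sums satisfy $N(M\#M')\le N(M)+N(M')$, and products satisfy $N(M\times M')\le CN(M)N(M')$. We shall also glue manifolds in a row.

\begin{lem}\label{chain}
Fix finitely many compact PL $n$--manifolds, called pieces. Suppose that each has an entrance and an exit, which are disjoint compact codimension zero submanifolds of its boundary, possibly empty. Fix finitely many PL homeomorphisms from exits to entrances. A manifold obtained by gluing $m$ pieces in a row by these maps has a triangulation with $O(m)$ simplices.
\end{lem}
\begin{proof}
Triangulate each piece so that its entrance and its exit are subcomplexes. For each gluing map choose subdivisions of its source and target which make it simplicial. For each piece, and each choice of the maps used at its two ends, extend these two subdivisions to the piece. Only finitely many triangulated pieces arise. Glue them and subdivide barycentrically.
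\end{proof}

The ball of radius $r$ about a top simplex is the union of the top simplices which can be reached from it in at most $r$ steps, each step passing through a common vertex. We consider balls up to isomorphisms preserving the centre and the orientations.

\begin{dfn}
A sequence of closed oriented triangulated $n$--manifolds \emph{converges in the sense of Benjamini and Schramm} if, for every $r$, the law of the ball of radius $r$ about a uniformly chosen top simplex converges to a probability measure on the set of finite balls.
\end{dfn}

The set of finite balls is countable, so the laws converge in total variation. In particular the mean of any bounded function of the ball converges.

\section{The Hirzebruch formula}

A PL manifold has rational classes $L_i(M)\in H^{4i}(M;\Q)$. They are the $L$--classes of its stable tangent microbundle, they are multiplicative for products, and $\langle L_k(M),[M]\rangle=\sigma(M)$ when $M$ is closed and oriented of dimension $4k$. The monomials in the $L_i$ and those in the $p_i$ span the same space of characteristic numbers.

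We use the following form of the formula, due to Thom \cite{Th}, \cite[\S20]{MS}. Let $X$ be a closed oriented triangulated manifold of dimension $4i+r$, and let $g:X\to S^r$ be simplicial. The preimage $Z$ of an interior point of a top simplex is a closed oriented PL manifold with a product neighbourhood. If $u$ generates $H^r(S^r;\Z)$, then
\begin{equation}\label{thom}
\langle L_i(X)\cup g^*u,[X]\rangle=\pm\sigma(Z).
\end{equation}
The intersections of $Z$ with the simplices of $X$ are the cells of a decomposition of $Z$. Hence $|\sigma(Z)|$ is at most the number of simplices of $X$.

Recall that $\Omega_n^{SO}$ is finitely generated. The ring $\Omega_*^{SO}\otimes\Q$ is detected by Pontryagin numbers, and it is polynomial with one generator in each dimension $4k$. Any choice of an indecomposable element in each of these dimensions gives a system of generators. Let
\begin{equation}\label{log}
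\ell_k=L_k-\frac12\sum_{0<i<k}L_iL_{k-i}+\cdots
\end{equation}
be the component of degree $4k$ of $\log L$. Since $\log L$ is additive, $\ell_k$ vanishes on products of manifolds of positive dimension. Thus a class on which $\ell_k$ is nonzero is indecomposable.

\section{Computations with the combinatorial signature operator}

Let $M$ be closed, oriented and triangulated, of dimension $n=4k$, and put $N=N(M)$. For real $2k$--cochains $x,y$ set
$$S(x,y)=\sum_{(v_0,\dots,v_n)}\pm\, x(v_0,\dots,v_{2k})\,y(v_{2k},\dots,v_n).$$
The sum runs over all orderings of all top simplices, and the sign is $+$ when the ordering agrees with the orientation. Reversing the orderings shows that $S$ is symmetric. Every total order of the vertices of $M$ defines a cup product of cochains, and $S/(n+1)!$ is the average of the resulting pairings. Therefore on cocycles $S$ is $(n+1)!$ times the intersection form. Define
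$$Q=\begin{pmatrix}S&\delta^T\\ \delta&0\end{pmatrix}\qquad\text{on } C^{2k}(M;\R)\oplus C^{2k+1}(M;\R).$$

\begin{lem}\label{Q}
The matrix $Q$ is symmetric and integral, the sum of the squares of its entries is at most $CN$, and $\sign Q=\sigma(M)$.
\end{lem}
\begin{proof}
A nonzero entry of $S$ corresponds to two faces which span a top simplex, and this simplex is unique. So $S$ has at most $CN$ nonzero entries, each bounded by $(n+1)!$. The matrix $\delta$ has at most $CN$ nonzero entries, all equal to $\pm1$.

The subspace $0\oplus C^{2k+1}$ is isotropic, with orthogonal complement $\ker\delta\oplus C^{2k+1}$. Restriction to the orthogonal complement of an isotropic subspace does not change the signature. Hence $\sign Q$ is the signature of $S$ on $\ker\delta$, which is $\sigma(M)$.
\end{proof}

\section{The measured signature}

For bounded degrees the next result is a form of the approximation theorem of L\"uck and Schick \cite{LS2}; compare also Elek \cite{El}. We give the proof because our degrees are unbounded.

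\begin{prop}\label{limit}
If $(M_j)$ converges in the sense of Benjamini and Schramm, then $\sigma(M_j)/N(M_j)$ converges.
\end{prop}
\begin{proof}
Write $N_j=N(M_j)$ and let $Q_j$ be the matrix of Lemma~\ref{Q}. Fix an integer $D$. The proportion of top simplices having a vertex of degree greater than $D$ tends to a number $\epsilon(D)$, and $\epsilon(D)\to0$ as $D\to\infty$. Let $Q_{j,D}$ be obtained from $Q_j$ by replacing with zero the rows and columns of all simplices having such a vertex. The signature changes by at most the number of these rows, so
$$\limsup_j\frac{|\sign Q_j-\sign Q_{j,D}|}{N_j}\le C\epsilon(D).$$

The operator norms of the $Q_{j,D}$ are bounded in terms of $n$ and $D$. For a polynomial $f$ we have
$$\tr f(Q_{j,D})=\sum_{s}\ \sum_{a\subset s}\frac{f(Q_{j,D})_{aa}}{\deg a},$$
where $s$ runs over the top simplices and $a$ over their faces of dimension $2k$ and $2k+1$. The inner sum is a bounded function of a ball of fixed radius about $s$. Hence $\tr f(Q_{j,D})/N_j$ converges. By the Weierstrass theorem the same holds for every continuous $f$.

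Take $0<\gamma<1$ and $f(\lambda)=\max(-1,\min(1,\lambda/\gamma))$. Then $|\sign Q_{j,D}-\tr f(Q_{j,D})|$ is at most the number of eigenvalues with $0<|\lambda|\le\gamma$. By Lemmas~\ref{Q} and~\ref{window} this number is at most $CN_j/\log(1/\gamma)$. The upper and lower limits of $\sigma(M_j)/N_j$ therefore differ by at most
$$C\epsilon(D)+C/\log(1/\gamma),$$
which is arbitrarily small.
\end{proof}

\section{The upper bound}

In this section $M$ is closed, oriented and triangulated, $n=4k$ and $N=N(M)$. Fix $0<i<k$ and put $r=n-4i$. For a real $r$--cocycle $x$ write
$$F(x)=\langle L_i(M)\cup[x],[M]\rangle .$$
We bound $F$ by signatures, and then pass from $F$ to a cocycle representing $L_i(M)$.

\subsubsection{Cocycles and signatures}

\begin{lem}\label{small}
If $x$ is an integral cocycle whose values have absolute value at most $r+2$, then $|F(x)|\le CN$.
\end{lem}
\begin{proof}
Let $Y$ be the $\Delta$--complex whose $d$--simplices, for $d\le n$, are the integral $r$--cocycles on the standard $d$--simplex with values in $[-r-2,r+2]$. The face maps are the restrictions. This is a finite complex which depends only on $n$ and $r$, and it carries a tautological cocycle $\iota$. After ordering the vertices of $M$, the cocycle $x$ defines a map of $\Delta$--complexes $f:M\to Y$ with $f^*\iota=x$.

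The number $r+1$ is odd. By Serre's theorem \cite{Se}, every integral class of odd degree on a finite complex has a nonzero multiple which is induced by a map to a sphere. So there is $g:Y\times S^1\to S^{r+1}$ such that $g^*u=a\,[\iota]\times w$, where $a$ is a nonzero integer and $w$ generates $H^1(S^1;\Z)$. We may take $g$ simplicial for a fixed triangulation refining the product cell structure.

Pull this triangulation back by $f\times\mathrm{id}$. We obtain a triangulation of $M\times S^1$ with at most $CN$ simplices, on which $g\circ(f\times\mathrm{id})$ is simplicial. Formula \eqref{thom} gives $|aF(x)|=|\sigma(Z)|\le CN$.
\end{proof}

\begin{lem}\label{large}
If $x$ is an integral cocycle whose values have absolute value at most $B$, where $B\ge1$, then $|F(x)|\le CNB^C$.
\end{lem}
\begin{proof}
Give every simplex the standard Euclidean metric, and let $\omega$ be the Whitney form of $x$ \cite{Wh}. It is a closed piecewise smooth form which represents the real class of $x$, and its norm is at most $CB$. Each barycentric subdivision multiplies the mesh by at most $n/(n+1)$. After $O(1+\log B)$ subdivisions we reach a triangulation $M'$ such that $N(M')\le CNB^C$ and the integral of $\omega$ over every $r$--simplex has absolute value at most $1$.

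These integrals form a real cocycle $x_1$ on $M'$. Let $x_2$ be an integral cocycle on $M'$ in the class of $x$, and write $x_2=x_1+\delta a$ with $a$ a real cochain. Orient the simplices, and let $\lfloor a\rfloor$ be the cochain of the integer parts of the values of $a$. Then
$$x_2-\delta\lfloor a\rfloor=x_1+\delta(a-\lfloor a\rfloor)$$
is an integral cocycle in the class of $x$, with values bounded by $1+(r+1)$. Apply Lemma~\ref{small} on $M'$.
\end{proof}

\subsubsection{Inverting Poincar\'e duality}

\begin{prop}\label{cocycle}
The class $L_i(M)$ is represented by a real simplicial cocycle of norm at most $e^{CN}$.
\end{prop}
\begin{proof}
Let $\Pi$ be the orthogonal projection of $C^r(M;\R)$ onto $\ker\delta$. By Lemma~\ref{window} there is a positive integer $D\le e^{CN}$ such that $D\Pi$ is an integral matrix. Let $e_s$ be the basic cochain of an $r$--simplex $s$. Then $D\Pi e_s$ is an integral cocycle with values bounded by $D$, and Lemma~\ref{large} gives $|F(\Pi e_s)|\le e^{CN}$.

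The chain $\zeta=\sum_sF(\Pi e_s)\,s$ thus has norm at most $e^{CN}$, and $x(\zeta)=F(\Pi x)$ for every cochain $x$. This expression vanishes on coboundaries and equals $F(x)$ on cocycles. Hence $\zeta$ is a cycle representing $L_i(M)\cap[M]$.

Order the vertices and consider the map
$$A:C^{4i}\oplus C_{r+1}\longrightarrow C^{4i+1}\oplus C_r,\qquad A(c,w)=(\delta c,\ c\cap[M]-\partial w).$$
Its matrix has at most $CN$ nonzero entries, all equal to $\pm1$. Indeed, each top simplex contributes one entry to the cap product, and it is determined by its front and back faces. The vector $(0,\zeta)$ lies in the range of $A$. By Lemma~\ref{window} the nonzero singular values of $A$ are at least $e^{-CN}$, so $(0,\zeta)$ has a preimage $(c,w)$ of norm at most $e^{CN}$. The cochain $c$ is a cocycle, and by Poincar\'e duality it represents $L_i(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{growth}(1)]
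The number $L_k[M]=\sigma(M)$ is at most $CN$ in absolute value. Any other monomial $L_{i_1}\cdots L_{i_l}[M]$ can be computed with the cocycles of Proposition~\ref{cocycle}. It is then a sum of $N$ products of $l\le k$ numbers, each bounded by $e^{CN}$.
\end{proof}

\section{The manifolds with boundary}

Let $k\ge2$ and $n=4k$, and put $q=n-4$. The aim of this section is the following statement.

\begin{prop}\label{generators}
There is an indecomposable class $y_k\in\Omega^{SO}_{4k}\otimes\Q$ with $\sigma(y_k)=0$ and with the following property. For every integer $t$, the class $ty_k$ is represented by a smooth simply connected closed manifold $E_k(t)$ with at most $C\log(2+|t|)$ simplices.
\end{prop}

\subsubsection{Block bundles over spheres}

\begin{lem}\label{block}
For every $b\ge1$ there is an orientation preserving PL homeomorphism $\beta_b$ of $S^{4b-1}\times D^3$, equal to the identity on $S^{4b-1}\times0$, with the following property. The stable tangent bundle of
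$$(D^{4b}\times D^3)\cup_{\beta_b}(D^{4b}\times D^3)\simeq S^{4b}$$
comes from a vector bundle, and its class $L_b$ is nonzero.
\end{lem}
\begin{proof}
By Rourke and Sanderson \cite{RS}, stabilization $G_3/\widetilde{PL}_3\to G/PL$ is a homotopy equivalence. The homotopy groups of $G$ and of $PL/O$ are finite. Therefore the images of $\pi_{4b}(B\widetilde{PL}_3)$ and of $\pi_{4b}(BO)$ both have finite index in $\pi_{4b}(BPL)$. The latter group has rank one, and it is rationally detected by $L_b$.

Choose a block bundle of rank $3$ over $S^{4b}$ whose stable class has infinite order and comes from $\pi_{4b}(BO)$. Trivialize it over the two hemispheres and let $\beta_b$ be the clutching map. The stable tangent bundle of the total space restricts on $S^{4b}$ to the stable class of the block bundle.
\end{proof}

\subsubsection{Twisting numbers}

Let $V=S^3\times D^3$, and let $\iota:V\to S^6=\partial(D^4\times D^3)$ be the inclusion. Give $V$ and $S^6$ the stable framings induced by $D^4\times D^3$. An orientation preserving PL embedding $g$ of $V$ into $V$ or into $S^6$ has a stable derivative $V\to PL$, which defines an element of $\pi_3(PL)$. Let $\tw(g)\in\Q$ be the value of $L_1$ on the bundle over $S^4$ with this clutching element.

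For an embedding $h:V\to V$, let $\deg h$ be its degree on $H_3(V)$. The chain rule gives
\begin{equation}\label{rule}
\tw(g\circ h)=\deg(h)\,\tw(g)+\tw(h).
\end{equation}
Attach the handle $D^4\times D^3$ to a $7$--ball along an embedding $e:V\to S^6$. The stable tangent bundle of the result is obtained by clutching two trivial bundles with the derivative of $e$. Hence
\begin{equation}\label{L1}
\langle L_1,z\rangle=\tw(e),
\end{equation}
where $z$ is the generator of $H_4$ given by the core of the handle, with a fixed orientation convention.

We use two embeddings of $V$ into itself. The first is $\tau=\beta_1$. It has degree $1$, and $\lambda:=\tw(\tau)\ne0$ by Lemma~\ref{block} and \eqref{L1}. The second is an orientation preserving embedding $j:V\to\operatorname{int}V$ of degree $2$. To obtain it, represent twice the generator of $\pi_3(V)$ by a smoothly embedded sphere. This is possible by the Whitney trick, since $V$ is a simply connected $6$--manifold. The normal bundle is trivial because $\pi_2(SO(3))=0$. Take a tubular neighbourhood and a PL approximation.

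For $m\ge0$ and $\varepsilon=(\varepsilon_0,\dots,\varepsilon_m)\in\{-1,0,1\}^{m+1}$ put
$$e_\varepsilon=\iota\circ\tau^{\varepsilon_m}\circ j\circ\tau^{\varepsilon_{m-1}}\circ\cdots\circ j\circ\tau^{\varepsilon_0}.$$
By \eqref{rule}, there is a number $a_m$ independent of $\varepsilon$ such that
\begin{equation}\label{binary}
\tw(e_\varepsilon)=a_m+\lambda\sum_{i=0}^m\varepsilon_i2^i .
\end{equation}

Let $U_\varepsilon=D^7\cup_{e_\varepsilon}(D^4\times D^3)$. This manifold can be assembled from a row of pieces $K_0,\dots,K_{m+1}$:
\begin{itemize}
\item $K_0=D^4\times D^3$, with exit $V$;
\item $K_i=V\times[0,1]$ for $1\le i\le m$, with entrance $j(V)\times0$ and exit $V\times1$;
\item $K_{m+1}=D^4\times D^3$, with entrance $V$.
\end{itemize}
Glue the exit of $K_i$ to the entrance of $K_{i+1}$ by $j\circ\tau^{\varepsilon_i}$ for $i<m$, and by $\tau^{\varepsilon_m}$ for $i=m$.

To see that the result is $U_\varepsilon$, start from the ball $K_{m+1}$ and add $K_m,\dots,K_1$ in this order. Each is a collar attached along the whole of $V\times1$ by some embedding $g$ of $V$ into the boundary of a ball. The union is again a ball, and the inclusion of $V\times0$ into its boundary is equivalent to $g$. At the end $K_0$ is a handle attached to a ball along $e_\varepsilon$.

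\subsubsection{The plumbing}

The product $U_\varepsilon\times D^{q-3}$ has dimension $n$ and contains the $4$--handle $K_0\times D^{q-3}=D^4\times D^q$. Choose a smaller concentric disc in $D^4$ and identify it with $D^3\times D^1$. Then
$$D^3\times D^1\times S^{q-1}\subset\partial(U_\varepsilon\times D^{q-3}).$$
Attach a $q$--handle along this region by $\beta_{k-1}\times\mathrm{id}_{D^1}$, with the factors in the appropriate order. Call the result $W_\varepsilon$, and orient it by a fixed orientation of $K_0\times D^{q-3}$.

The new handle meets only the piece $K_0\times D^{q-3}$, away from its exit. We may regard it as a part of that piece. Lemma~\ref{chain} then gives a triangulation with
\begin{equation}\label{size}
N(W_\varepsilon)\le C(m+1).
\end{equation}

\begin{lem}\label{sphere}
The manifold $W_\varepsilon$ is smoothable, and its boundary is a PL sphere.
\end{lem}
\begin{proof}
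The manifold has one handle in each of the indices $0$, $4$ and $q$ (two $4$--handles when $q=4$). The last handle is attached along the belt sphere of the previous one, which bounds the cocore. Hence $W_\varepsilon\simeq S^4\vee S^q$. The first sphere represents the class $z$ of $U_\varepsilon$. The second, which we call $\Sigma$, is the union of the cocore of the $4$--handle and the core of the $q$--handle.

The two cycles meet transversally at one point, so $z\cdot\Sigma=\pm1$, with a sign independent of $\varepsilon$. If $q=4$ we also have $z\cdot z=\Sigma\cdot\Sigma=0$, because each of the two cycles has a neighbourhood which is a product with $D^1$. In all cases the intersection pairing is unimodular, so $\partial W_\varepsilon$ is a homology sphere. All handles have index at most $n-4$, so $\pi_1(\partial W_\varepsilon)=\pi_1(W_\varepsilon)=1$. Since $n-1\ge7$, the boundary is a PL sphere by the generalized Poincar\'e conjecture \cite{Sm}.

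The stable tangent bundle comes from a vector bundle on $\Sigma$ by Lemma~\ref{block}. The same is true on $S^4$, because $\pi_3(PL/O)=0$. By smoothing theory \cite{HM}, $W_\varepsilon$ is smoothable.
\end{proof}

Let $M_\varepsilon$ be the union of $W_\varepsilon$ and the cone on its boundary. It is a closed simply connected combinatorial manifold, and $N(M_\varepsilon)\le C(m+1)$ by \eqref{size}.

\subsubsection{The characteristic numbers}

Put $\mu=\langle L_{k-1},\Sigma\rangle$. This number is nonzero by Lemma~\ref{block}, and it does not depend on $\varepsilon$. Let $u\in H^4(M_\varepsilon)$ and $v\in H^q(M_\varepsilon)$ be the basis dual to $z,\Sigma$. Then $uv[M_\varepsilon]=\pm1$.

If $k=2$, the intersection form is hyperbolic, with $u^2=v^2=0$. By \eqref{L1} we have $L_1=\tw(e_\varepsilon)u+\mu v$. Therefore
$$L_2[M_\varepsilon]=\sigma(M_\varepsilon)=0,\qquad L_1^2[M_\varepsilon]=\pm2\mu\tw(e_\varepsilon).$$

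If $k\ge3$, the cohomology lies in degrees $0,4,q,n$, so the signature is zero. We have $L_1=\tw(e_\varepsilon)u$ and $L_{k-1}=\mu v$. Moreover $u^2=0$. This is clear unless $q=8$, and in that case $u^2$ vanishes on the sphere $\Sigma$, which generates $H_8$. Thus the only monomial in the $L$--classes which can be nonzero on $M_\varepsilon$ is
$$L_1L_{k-1}[M_\varepsilon]=\pm\mu\tw(e_\varepsilon).$$

\begin{proof}[Proof of Proposition~\ref{generators}]
The group of smooth homotopy $(n-1)$--spheres is finite \cite{KM}; let $\theta$ be its order. Smooth $W_\varepsilon$ and take the boundary connected sum of $\theta$ copies. Its boundary is the standard smooth sphere, so it can be closed with a smooth disc. By the Alexander trick the underlying PL manifold is the connected sum $\#^\theta M_\varepsilon$, which is therefore smoothable.

Given $t$, put $m=\lfloor\log_2(1+|t|)\rfloor$ and choose $\varepsilon$ with $\sum\varepsilon_i2^i=t$. Let $\mathbf 0$ be the zero sequence of the same length, and set
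$$E_k(t)=(\#^\theta M_\varepsilon)\ \#\ (\#^\theta(-M_{\mathbf 0})).$$
This manifold is smooth and simply connected, and it has at most $C\log(2+|t|)$ simplices. By \eqref{binary}, the value of $L_1L_{k-1}$ on it is $t$ times a nonzero constant depending only on $k$. All the other monomials in the $L$--classes vanish on it. Hence its rational class is $ty_k$, where $y_k$ is the class of $E_k(1)$, and $\sigma(y_k)=0$. By \eqref{log}, $\ell_k(y_k)\ne0$, so $y_k$ is indecomposable.
\end{proof}

\section{Complexity $=$ signature $+$ logarithm}

\subsubsection{A basis of the cobordism group}

Let $y_1$ be the class of $E_1(1):=\mathbb{CP}^2$. By Proposition~\ref{generators},
$$\Omega^{SO}_*\otimes\Q=\Q[y_1,y_2,\dots].$$
For a partition $I$ of $k$ let $y_I$ be the corresponding monomial. The signature is $1$ on $y_1^k$ and vanishes on every other $y_I$.

For $I\ne(1,\dots,1)$, choose a part $i\ge2$ of $I$. Let $X_I(t)$ be the product of $E_i(t)$ with the manifolds $E_l(1)$, where $l$ runs over the remaining parts. Then $X_I(t)$ is smooth and simply connected, and
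\begin{equation}\label{XI}
[X_I(t)]=t\,y_I\ \text{ in }\Omega_n^{SO}\otimes\Q,\qquad N(X_I(t))\le C\log(2+|t|).
\end{equation}

\subsubsection{The proofs}

\begin{proof}[Proof of Theorem~\ref{growth}(2)]
If $\varphi$ is not a multiple of the signature, then $\varphi(y_I)\ne0$ for some $I\ne(1,\dots,1)$. By \eqref{XI}, the manifold $X_I(2^m)$ has at most $C(m+1)$ simplices, and $\varphi$ takes the value $2^m\varphi(y_I)$ on it. Choose $m$ as large as the bound $N$ allows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{complexity}]
The lower bound follows from $|\sigma(M)|\le CN(M)$ and Theorem~\ref{growth}(1).

For the upper bound, write $x=\sum_Ix_Iy_I$ in $\Omega_n^{SO}\otimes\Q$. The coefficients satisfy $|x_I|\le C\|x\|$, and the coefficient of $y_1^k$ is the integer $\sigma(x)$. Let $X$ be the disjoint union of $|\sigma(x)|$ suitably oriented copies of $(\mathbb{CP}^2)^k$ and of the manifolds $X_I(\lfloor x_I\rfloor)$ for $I\ne(1,\dots,1)$. By \eqref{XI},
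$$N(X)\le C\big(|\sigma(x)|+\log(2+\|x\|)\big).$$
The coordinates of $x-[X]$ in the basis $(y_I)$ lie in $[0,1)$. Since $\Omega_n^{SO}$ is finitely generated, only finitely many classes have this property. Fix a nonempty triangulated smooth representative of each, and add the appropriate one to $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{only} and Corollary~\ref{asph}]
{\bf First step.} Assume (1). Statement (2) is the homological estimate, and (3) is Proposition~\ref{limit}. For (4), the signature of a closed PL manifold equals its $L^2$--signature \cite{LS1}. So it is bounded by the middle $L^2$--Betti number, which is at most a multiple of the integral foliated simplicial volume \cite{Sch}.

\medskip
\noindent{\bf Second step.} Assume that (1) fails. For large $j$, Theorem~\ref{growth} gives a connected manifold $X_j$ with $N(X_j)\le j$ and $|\varphi(X_j)|\ge e^{cj}$. So (2) fails.

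Let $T_j=\R^n/j\Z^n$, with a fixed $\Z^n$--periodic triangulation, and put $M_j=T_j\#X_j$. For fixed $r$, all but $O(j)$ of the top simplices of $M_j$ have the same ball of radius $r$ as in $T_j$. As $N(M_j)$ is comparable to $j^n$, the sequence $(M_j)$ converges in the sense of Benjamini and Schramm. But $\varphi(M_j)=\varphi(X_j)$, so $|\varphi(M_j)|/N(M_j)\to\infty$. Thus (3) fails.

\medskip
\noindent{\bf Third step.} We use the strict hyperbolization of Charney and Davis \cite[Theorem 7.6]{CD}, which builds on \cite{DJ}. It assigns to a closed triangulated manifold $X$ a closed locally CAT$(-1)$ PL manifold $\mathcal H(X)$ and a map $\mathcal H(X)\to X$. This map is onto in homology and pulls back the rational Pontryagin classes of $X$ to those of $\mathcal H(X)$. The construction replaces the simplices of the barycentric subdivision by copies of fixed compact pieces, so $N(\mathcal H(X))\le CN(X)$.

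Let $A_j$ be an oriented component of $\mathcal H(X_j)$ on which the map has nonzero degree. It is aspherical with word hyperbolic fundamental group, and
$$|\varphi(A_j)|\ge|\varphi(X_j)|\ge e^{cj},\qquad N(A_j)\le Cj.$$
Both the simplicial volume and the integral foliated simplicial volume of $A_j$ are at most $N(A_j)$ \cite{FLPS}. Hence (4) fails, and Corollary~\ref{asph} follows.
\end{proof}

\begin{rem}{\bf Local formulae.}
Suppose that $\varphi(M)=\sum_vf(\operatorname{link}v)$ is a local formula in the sense of \cite{LR,Ga}, and that $\varphi$ is not a multiple of the signature. A manifold with $N$ simplices has at most $(n+1)N$ vertices, and each link has at most $N$ simplices. By Theorem~\ref{growth}, for large $N$ the maximum of $|f|$ on spheres with at most $N$ simplices is at least $e^{cN}$ for some $c>0$. Thus no local formula for $\varphi$ has coefficients of subexponential growth.
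\end{rem}

\begin{rem}{\bf What is not proved.}
Theorem~\ref{complexity} concerns the smallest representative of a cobordism class. It does not decide Gromov's conjecture on the size of a null--cobordism. Also, Corollary~\ref{asph} leaves open whether the signature of an aspherical manifold is bounded by a multiple of its ordinary simplicial volume.
\end{rem}

\appendix
\section{Spectral density of integral matrices}

The following lemma is the finite--dimensional core of L\"uck's approximation theorem \cite{Lu}. We state it with the sum of the squares of the entries in place of the operator norm. In this form it needs no bound on the degrees.

\begin{lem}\label{window}
Let $A$ be an integral matrix, and suppose that the sum of the squares of its entries is at most $R$.
\begin{enumerate}
\item For $0<\gamma<1$, at most $R/(2\log(1/\gamma))$ singular values of $A$ lie in $(0,\gamma]$.
\item Every nonzero singular value of $A$ is at least $e^{-R/2}$.
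\item If $\Pi$ is the orthogonal projection onto $\ker A$, there is a positive integer $D\le e^R$ such that $D\Pi$ is integral.
\end{enumerate}
\end{lem}
\begin{proof}
Let $s_1,\dots,s_\rho$ be the nonzero singular values, so that $\sum s_i^2\le R$. Write the characteristic polynomial of $A^TA$ as $T^ah(T)$ with $h(0)\ne0$. The polynomial $h$ has integral coefficients, so $D=|h(0)|=\prod s_i^2$ is a positive integer. Since $s^2\le e^{s^2}$, we have $D\le e^R$. Moreover $h(A^TA)=h(0)\Pi$, which proves (3).

If $\nu$ of the $s_i$ are at most $\gamma$, then $1\le D\le\gamma^{2\nu}e^R$. This proves (1). If the least $s_i$ is smaller than $1$, taking it as $\gamma$ proves (2).
\end{proof}

\end{document}
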